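\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{enumitem}
\usepackage[toc,page]{appendix}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\UW}{\mathrm{UW}}
\newcommand{\spt}{\mathrm{spt}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\id}{\mathrm{id}}
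\newcommand{\mres}{\mathbin{\llcorner}}

\title{Riesz Capacity and Urysohn Width}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that a compact subset of $\R^n$ of topological dimension at least $d$ has positive capacity for the $d$-dimensional Riesz kernel, in every codimension. If its Urysohn $(d-1)$-width is $w$, then its intersection with some ball of radius $w$ has capacity at least $cw^d$. This extends to all dimensions the classical estimate for the analytic capacity of a continuum. We construct on the set a Frostman measure whose density decays exponentially in its own Jones square function. Nothing is assumed about the measure of the set or about its topology at small scales. We deduce that the Hausdorff dimension exceeds $d$ when the set is porous along $d$-planes on average over the scales. In particular, this holds for all the sheets of fractal percolation.
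\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Background}
A planar continuum $E$ is large in ways that its length does not record. By Koebe's theorem, its analytic capacity is at least $\diam(E)/4$. Jones gave a real-variable proof of such a bound using the curvature of measures (see \cite[Section 3.5]{Pajot}). Bishop and Jones proved in \cite{BJ} that if $E$ deviates from lines by a proportion $\beta$ at all points and scales, then its Hausdorff dimension is at least $1+c\beta^2$. Graczyk, Jones and Mihalache refined this in \cite{GJM} by constructing, on continua of diameter $1$, probability measures such that
\begin{equation}\label{GJM}
    \mu(B(x,r)) \leq Cr\exp\left(-c\int_r^1 \beta_E(x,t)^2\,\frac{dt}{t}\right),
\end{equation}
where the $\beta_E$ are the numbers of Jones.

A compact set contains a nontrivial continuum if and only if its topological dimension is at least $1$. We study what becomes of these theorems for compact sets of topological dimension at least $d$. Analytic capacity is then replaced by the following quantity.

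\begin{defi}[Riesz capacity]
For a compact set $E\subset\R^n$, the capacity $\gamma_d(E)$ is the supremum of $|\langle T,1\rangle|$ over the real distributions $T$ supported in $E$ such that $T * (x/|x|^{d+1})$ is a function bounded by $1$.
\end{defi}

In the plane, $\gamma_1$ is comparable to analytic capacity \cite{Tolsa03}. In $\R^n$, $\gamma_{n-1}$ is the Lipschitz harmonic capacity. The capacity $\gamma_d$ vanishes when $\HH^d(E)=0$ and is positive when $\dim_H E>d$. In the critical dimension it depends on the geometry of the set and not only on its size: the four-corner Cantor set has positive length and zero capacity.

We review four groups of earlier results.

The first concerns size alone. By Szpilrajn's theorem \cite[Chapter VII]{HW}, a compact set of topological dimension at least $d$ has positive $\HH^d$ measure. Guth asked in \cite{Guth} for a quantitative form in terms of the Urysohn width and the Hausdorff content, and Liokumovich, Lishak, Nabutovsky and Rotman proved it in \cite{LLNR}. As the Cantor set shows, a lower bound on the content gives no lower bound on the capacity.

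The second concerns sets of finite measure. David and Semmes proved in \cite{DS} that a topologically nondegenerate set has a large intersection with a uniformly rectifiable set. Their constants depend on an upper bound for $\HH^d(E)$.

The third assumes a nondegeneracy condition at \emph{every} point and scale. Under a topological condition of this kind, David \cite{David} and Villa \cite{Villa} extended the theorem of Bishop and Jones to all dimensions. D\k{a}browski and Villa \cite{DV} obtained both a dimension bound and the estimate $\gamma_d(E)\geq c\,\diam(E)^d$ for sets with plenty of big projections in every ball. A continuum is automatically nondegenerate at all points and scales. This is false for a topological disk of dimension $d\geq2$, which can have arbitrarily thin tentacles everywhere.

The fourth is specific to codimension one. Volberg asked whether the graphs of continuous functions on the unit cube of $\R^{n-1}$ have Lipschitz harmonic capacity bounded from below. Mas, Melnikov and Tolsa present this as an analogue of the estimate for continua and approach it by duality for harmonic gradients (see \cite{MMT} and its erratum). We claim no priority for this special case. Our subject is the general problem, for arbitrary compact sets and in arbitrary codimension.

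\subsection{Main Results}
\textbf{Notation} We fix integers $1\leq d<n$. The balls $B(x,r)$ are open. If $B$ is a ball or a cube, $\lambda B$ is its concentric dilate by $\lambda$. We write $\HH^d$ for the Hausdorff measure, $\LL^n$ for the Lebesgue measure, and $\HH^m_\infty(A)$ for the infimum of $\sum\diam(A_i)^m$ over the countable covers of $A$. Planes are affine. The letters $C$ and $c$ denote positive constants which may change at each occurrence. Unless otherwise stated, they depend only on $n$ and on the exponent $p$ fixed in \eqref{range}.

The statements below use three notions from Subsection \ref{sub_defi}. The width $\UW_{d-1}(E)$ is positive exactly when $E$ has topological dimension at least $d$. The coefficient $\beta_\mu(x,r)$ is small when $\mu$ is light in $B(x,r)$ or concentrated near a $d$-plane. The coefficient $\eta_E(x,r)$ is small when $E$ nearly \emph{contains} a flat $d$-disk crossing $B(x,r)$. The full versions are Theorem \ref{thm_frostman} and Corollaries \ref{cor_capacity} and \ref{cor_dimension}.

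\begin{thm*}[Frostman measure]
Let $E\subset\R^n$ be compact and let $0<w\leq\UW_{d-1}(E)$. There exist a closed ball $B$ of radius $w$ and a measure $\mu$ on $E\cap B$, of mass $cw^d$, such that for all $x\in E$ and $0<r\leq w$,
\begin{equation*}
    \mu(B(x,r))\leq r^d\exp\left(-\kappa\int_r^w\left[\beta_\mu(x,t)^2+\eta_E(x,t)^2\right]\frac{dt}{t}\right).
\end{equation*}
The constants $c,\kappa>0$ depend only on $n$ and $p$.
\end{thm*}

This is a $d$-dimensional counterpart of \eqref{GJM}, a direction of research proposed in \cite{GJM}. The term $\beta_\mu$ makes the smooth odd singular integrals bounded on $L^2(\mu)$, and gives the capacity estimate.

\begin{cor*}[Capacity]
Let $E\subset\R^n$ be compact and let $0<w\leq\UW_{d-1}(E)$. There exists a closed ball $B$ of radius $w$ such that
\begin{equation*}
    \gamma_d(E\cap B)\geq c(n)\,w^d.
\end{equation*}
In particular, if $\gamma_d(E)=0$, then $E$ has topological dimension at most $d-1$.
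\end{cor*}

For a continuum, $\UW_0$ is the diameter, so we recover the planar estimate up to the constant. The corollary also says that, in Euclidean space, the Hausdorff content can be replaced by the capacity in the theorem of \cite{LLNR}. Unlike \cite{DS}, it needs no bound on the measure. Unlike \cite{DV}, its assumption involves a single scale.

The term $\eta_E$ gives a stability statement for Szpilrajn's theorem.

\begin{cor*}[Dimension]
Let $E\subset\R^n$ be compact, of topological dimension at least $d$, and let $\delta\geq0$. If
\begin{equation*}
    \liminf_{r\to0}\frac{1}{\log(1/r)}\int_r^1\eta_E(x,t)^2\,\frac{dt}{t}\geq\delta
\end{equation*}
for $\HH^d$-a.e. $x\in E$, then $\dim_H E\geq d+\kappa\delta$.
\end{cor*}

The gain is quadratic in the coefficients, as in \cite{BJ,GJM,Villa}. Those papers measure how far $E$ is from being contained in a plane. Under our assumption this would not suffice (Remark \ref{rmk_outer}), so the corollary complements their theorems and does not contain them. It applies to sets whose topology at small scales is unknown, such as the sheets of fractal percolation (Corollary \ref{cor_percolation}).

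The heart of the proof is a lower bound for weighted covers of $E$. The weights are not bounded away from zero. We treat one level of the weight at a time, by a minimization problem in which the area is counted with only two values. The minimizing sequences are then quasiminimizing with a constant that depends only on $n$. The idea of producing a quasiminimal set by a weighted minimization comes from \cite{DS} and is also central in \cite{David,Villa}. We pass to the limit with a theorem of Labourie \cite{Labourie}, which spares us from proving that a minimizer exists. A fixed point argument finally allows the weights to depend on the measure being constructed.

\subsection{Main Definitions}\label{sub_defi}
\subsubsection{The Width}
\begin{defi}[Urysohn width]
Let $E$ be a compact metric space and $m\geq0$ an integer. The width $\UW_m(E)$ is the infimum of the $w>0$ for which $E$ has a finite open cover by sets of diameter $\leq w$, each point belonging to at most $m+1$ of them.
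\end{defi}

The topological dimension of $E$ is the least $m$ such that $\UW_m(E)=0$. If $E\subset\R^n$ and $g\colon E\to\R^n$ is continuous with $|g-\id|\leq s$, we can pull back covers of $g(E)$ to get
\begin{equation}\label{width_move}
    \UW_m(E)\leq\UW_m(g(E))+2s.
\end{equation}
We use the following result twice. Another proof is given in \cite{Papasoglu}.

\begin{thm}[\cite{LLNR}]\label{thm_LLNR}
For each integer $m\geq1$ there exists $\varepsilon_m>0$ with the following property. If $E$ is a compact metric space, $r>0$, and every closed ball $B$ of radius $r$ in $E$ satisfies $\HH^m_\infty(B)\leq\varepsilon_mr^m$, then $\UW_{m-1}(E)\leq r$.
\end{thm}

\subsubsection{The Flatness Coefficients}
We fix an exponent $p$ such that
\begin{equation}\label{range}
    2\leq p\leq\infty\ \text{ if } d=1,\qquad 2\leq p<\infty\ \text{ if } d=2,\qquad 2\leq p<\tfrac{2d}{d-2}\ \text{ if } d\geq3.
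\end{equation}

\begin{defi}
For a finite Borel measure $\mu$, a point $x\in\R^n$ and $r>0$, we set $\theta_\mu(x,r)=r^{-d}\mu(B(x,r))$ and
\begin{equation}
    \beta_\mu(x,r)^2=\inf_V\ \frac{1}{r^{d+2}}\int_{B(x,r)}\dist(y,V)^2\,d\mu(y),
\end{equation}
where $V$ ranges over the $d$-planes. For a compact set $E$ and $x\in E$, we set
\begin{equation}
    \eta_E(x,r)=\inf_V\ \frac{1}{r^{1+d/p}}\,\|\dist(\cdot,E)\|_{L^p(V\cap B(x,r))},
\end{equation}
where $V$ ranges over the $d$-planes which meet $B(x,r/2)$ and the norm is taken with respect to $\HH^d$.
\end{defi}

We denote by $\mathcal{M}(E)$ the set of Borel measures $\nu$ on $E$ such that $\nu(B(x,r))\leq r^d$ for all $x\in E$ and $r>0$. Such a measure gives mass at most $(2r)^d$ to any ball of radius $r$. For $\nu\in\mathcal{M}(E)$ and $x\in E$, we abbreviate
\begin{equation}
    \omega_\nu(x,r)=\beta_\nu(x,r)^2+\eta_E(x,r)^2.
\end{equation}
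Testing with a plane through $x$ shows that $\beta_\nu^2\leq\theta_\nu\leq1$ and $\omega_\nu\leq C$.

\begin{rmk}\label{rmk_outer}
In $\R^{d+1}$, add to the cube $[0,1]^d\times\{0\}$ the points $(z,2^{-j})$, where $j\geq0$ and $z\in[0,1]^d\cap2^{-j}\Z^d$. The result is a compact set of topological and Hausdorff dimension $d$. Yet it is far from lying in a $d$-plane in every small ball centered on the cube. This is why we use $\eta_E$ instead of the usual numbers $\beta_E$.
\end{rmk}

\subsubsection{Quasiminimizing Sequences}
A \emph{deformation} in an open ball $B$ is a Lipschitz map $f\colon\R^n\to\R^n$ such that $f(B)\subset B$ and the set $W_f=\{x \mid f(x)\neq x\}$ is relatively compact in $B$. An \emph{$L$-Lipschitz graph} is a set $\{z+f(z)\mid z\in P\}$, where $P$ is a $d$-dimensional linear subspace and $f\colon P\to P^\perp$ is $L$-Lipschitz.

\begin{prop}\label{prop_limit}
For each $K\geq1$, there exist $L,C_0\geq1$ (depending on $n$, $K$) with the following property. Let $X\subset\R^n$ be open. Let $(T_j)$ be relatively closed subsets of $X$, of finite $\HH^d$ measure, such that $\HH^d\mres T_j$ converges weakly in $X$ to a Radon measure $\nu$. Assume that there is a sequence $\delta_j\to0$ such that
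\begin{equation}\label{quasi}
    \HH^d(T_j\cap W_f)\leq K\HH^d(f(T_j\cap W_f))+\delta_j
\end{equation}
for every deformation $f$ in a ball contained in $X$. Then $\nu\leq K\HH^d$ and, whenever $x\in\spt(\nu)$ and $B(x,3s)\subset X$,
\begin{enumerate}[label=(\roman*)]
    \item $\nu(B(x,s))\leq C_0s^d$;
    \item some $L$-Lipschitz graph $\Gamma$ satisfies $\nu(\Gamma\cap B(x,s))\geq C_0^{-1}s^d$.
\end{enumerate}
\end{prop}

\begin{proof}
This is a combination of two published theorems. Let $Z=\spt(\nu)$. We apply \cite[Theorem 3.3]{Labourie} with the empty boundary and the energy $\HH^d$. Its assumption holds for every value of the error parameter $h>0$, which we let tend to $0$. It gives
\begin{equation}
    \HH^d\mres Z\leq\nu\leq K\HH^d\mres Z,
\end{equation}
and it says that $\HH^d(Z\cap W_f)\leq K\HH^d(f(Z\cap W_f))$ for every deformation $f$ in a ball contained in $X$.

Thus $Z\cap B(x,3s)$ is a quasiminimizer in $B(x,3s)$ in the sense of \cite{DS}. By \cite[Proposition 4.1 and Theorem 2.11]{DS}, $\HH^d(Z\cap B(x,s))$ is comparable to $s^d$, and there is a compact Ahlfors-regular set $Z'$, with big pieces of Lipschitz graphs, such that
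\begin{equation}
    Z\cap B(x,s)\subset Z'\subset Z\cap B(x,3s).
\end{equation}
All the constants depend only on $n$ and $K$. This gives (i). The diameter of $Z'$ is comparable to $s$, so the big piece of $Z'$ in a ball of center $x$ and radius comparable to $s$ gives (ii).
\end{proof}

For the rest of the paper, we set
\begin{equation}\label{def_eps}
    \varepsilon=\tfrac16\,2^{-n-1}
\end{equation}
and we fix the constants $L$, $C_0$ which correspond to $K=\varepsilon^{-1}$. They depend only on $n$. The word \emph{graph} will always mean $L$-Lipschitz graph.

\section{Carleson Families}
\subsection{Definition and Basic Properties}
Let $\DD$ be the set of half-open dyadic cubes $Q\subset\R^n$ of sidelength $\ell(Q)\leq1$. Those of sidelength $1$ are the \emph{unit cubes}.

\begin{defi}[Carleson family]
A \emph{Carleson family} is a function $a\colon\DD\to[0,\infty)$ such that for every graph $\Gamma$ and every ball $B(x,r)$ with $r\leq1$,
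\begin{equation}\label{carleson}
    \sum_{\substack{\ell(Q)\leq r\\ 3Q\cap\Gamma\cap B(x,r)\neq\emptyset}}a(Q)\ell(Q)^d\leq r^d.
\end{equation}
For $Q\in\DD$, we denote by $J_a(Q)$ the sum of $a(P)$ over the cubes $P\in\DD$ which contain $Q$, including $Q$ itself.
\end{defi}

Taking for $\Gamma$ a plane through the center of $Q$, we see that $a(Q)\leq1$.

We need a continuous version of $J_a$. Fix $N\in\N$ and define
\begin{equation}\label{def_u}
    u=\sum_{\ell(Q)\geq2^{-N}}a(Q)\varphi_Q,\qquad\varphi_Q(x)=\max\left\{0,1-\frac{\dist(x,Q)}{\ell(Q)}\right\}.
\end{equation}
The function $\varphi_Q$ equals $1$ on $Q$ and vanishes outside $3Q$. At a given point, at most $3^n$ functions $\varphi_Q$ of each generation are nonzero. Hence $u$ is bounded and continuous. For $0<s\leq1$, we write $u=u^s+u_s$, where $u^s$ collects the terms with $\ell(Q)>s$.

\begin{lem}\label{lem_u}
The following holds with a constant $C$ that depends only on $n$.
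\begin{enumerate}[label=(\roman*)]
    \item The function $u^s$ is $C/s$-Lipschitz.
    \item For every graph $\Gamma$ and every $x\in\R^n$, $\int_{\Gamma\cap B(x,s)}u_s\,d\HH^d\leq Cs^d$.
    \item For every integer $k\geq1$, every ball of radius $2^{-k}$ contains a point where $u\leq Ck$.
\end{enumerate}
\end{lem}

\begin{proof}
The sum of the terms of sidelength $2^{-j}$ is $2\cdot3^n2^j$-Lipschitz, and (i) follows by summing over $2^{-j}>s$. Since $\int_\Gamma\varphi_Q\,d\HH^d\leq C\ell(Q)^d$, (ii) follows from \eqref{carleson}. For (iii), take $s=2^{-k}$ and apply (ii) to a plane through the center of the ball. We find a point of the ball where $u_s\leq C$, and $u^s\leq3^nk$ everywhere.
\end{proof}

\subsection{Estimates for the Flatness Coefficients}
We show that the coefficients $\omega_\nu$ give rise to a Carleson family. For the numbers $\beta_\nu$, this is close to the estimates of Tolsa along Lipschitz graphs \cite{Tolsa15}. We give a direct proof.

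For a Lipschitz map $f\colon\R^d\to\R^m$, $m\leq n$, and a ball $\Delta\subset\R^d$ of radius $s$, let
\begin{equation}
    \alpha_f(\Delta)=\inf_A\ s^{-1-d/p}\|f-A\|_{L^p(\Delta)},
\end{equation}
where $A$ ranges over the affine maps. In the range \eqref{range}, Dorronsoro's theorem \cite{Dorronsoro} (see also \cite[Section 10]{DS91}) says that for every ball $\Delta$ of radius $r$,
\begin{equation}\label{dorronsoro}
    \int_\Delta\int_0^r\alpha_f(B(z,s))^2\,\frac{ds}{s}\,dz\leq C\,\mathrm{Lip}(f)^2r^d.
\end{equation}

\begin{lem}\label{lem_carleson}
Let $E\subset\R^n$ be compact and $\nu\in\mathcal{M}(E)$. For $Q\in\DD$, set
\begin{equation}\label{def_b}
    b(Q)=\sup\left\{\omega_\nu(x,t)\mid x\in E\cap3Q,\ 8\sqrt n\,\ell(Q)\leq t\leq16\sqrt n\,\ell(Q)\right\},
\end{equation}
with $b(Q)=0$ if $3Q$ does not meet $E$. Then $C_1^{-1}b$ is a Carleson family, for a constant $C_1$ that depends only on $n$ and $p$.
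\end{lem}

\begin{proof}
Fix a graph $\Gamma=F(P)$, where $F(z)=z+f(z)$, and a ball $B(x_0,r)$ with $r\leq1$. Let $\pi$ be the orthogonal projection onto $P$. Let $\mathcal{Q}$ be the set of cubes $Q$ which appear in the sum \eqref{carleson} for $\Gamma$ and $B(x_0,r)$, and such that $3Q$ meets $E$. For $Q\in\mathcal{Q}$, we write $\ell=\ell(Q)$, we choose $z_Q\in P$ with $F(z_Q)\in3Q\cap B(x_0,r)$, and we set
\begin{equation}
    B_Q=B(F(z_Q),19\sqrt n\,\ell),\qquad\Delta_Q=P\cap B(z_Q,20\sqrt n\,\ell).
\end{equation}
Every ball $B(x,t)$ in \eqref{def_b} lies in $B_Q$, and $\Delta_Q$ contains the $\ell$-neighborhood of $\pi(B_Q)$ in $P$. Within a generation, the balls $B_Q$ have bounded overlap. So do the disks $\Delta_Q$, because $z\in\Delta_Q$ implies $\dist(F(z),Q)\leq C\ell$. All the $B_Q$ lie in one ball of radius $Cr$, and all the $\Delta_Q$ in one disk of radius $Cr$.

We introduce
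\begin{equation}
    \psi(z)=\dist(F(z),E)\quad(z\in P),\qquad\zeta(y)=|y-F(\pi(y))|\quad(y\in\R^n).
\end{equation}

\emph{Step 1. We prove that}
\begin{equation}\label{three_sums}
    \sum_{Q\in\mathcal{Q}}\left[\left(\alpha_f(\Delta_Q)^2+\alpha_\psi(\Delta_Q)^2\right)\ell^d+\int_{\Delta_Q}\frac{\psi^2}{\ell^2}\,d\HH^d+\int_{B_Q}\frac{\zeta^2}{\ell^2}\,d\nu\right]\leq Cr^d.
\end{equation}
We have $\alpha_f(\Delta_Q)\leq C\alpha_f(B(z,s))$ for $z\in\Delta_Q$ and $40\sqrt n\,\ell\leq s\leq80\sqrt n\,\ell$, and the same holds for $\psi$. As $f$ and $\psi$ are $C$-Lipschitz, the first term is controlled by \eqref{dorronsoro} and the bounded overlap.

Since $3Q$ meets $E$, we have $\psi\leq C\ell$ on $\Delta_Q$. For a fixed $z$, the sum of $\psi(z)^2/\ell^2$ over the cubes such that $z\in\Delta_Q$ is therefore dominated by a geometric series, and is at most $C$. This controls the second term. The third is treated in the same way, using $\zeta\leq C\ell$ on $B_Q$ and $\nu(B(x_0,Cr))\leq Cr^d$.

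It remains to bound $\omega_\nu(x,t)\ell^d$ by $C$ times the bracket in \eqref{three_sums}, for $Q\in\mathcal{Q}$ and $(x,t)$ as in \eqref{def_b}. Let $A\colon P\to P^\perp$ be an affine map which realizes $\alpha_f(\Delta_Q)$. Comparing with the constant map $f(z_Q)$ gives $\|A-f(z_Q)\|_{L^p(\Delta_Q)}\leq C\ell^{1+d/p}$. All norms on the space of affine maps are equivalent, so $A$ is $C$-Lipschitz and $|A-f(z_Q)|\leq C\ell$ on $\Delta_Q$. Hence the function
\begin{equation}
    G=|f-A|
\end{equation}
is $C$-Lipschitz and $G\leq C\ell$ on $\Delta_Q$. We denote by $V$ the plane $\{z+A(z)\mid z\in P\}$.

\emph{Step 2. We estimate $\eta_E(x,t)$.}
If $G(z_Q)\geq\ell$, then $G\geq\ell/2$ on a disk of radius $c\ell$ around $z_Q$. In this case $\alpha_f(\Delta_Q)\geq c$, so $\eta_E(x,t)\leq C\alpha_f(\Delta_Q)$.

If $G(z_Q)<\ell$, then $\dist(x,V)<(3\sqrt n+1)\ell\leq t/2$, so $V$ can be used in the definition of $\eta_E(x,t)$. Since $\dist(z+A(z),E)\leq G(z)+\psi(z)$, we get
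\begin{equation}
    \eta_E(x,t)\leq C\alpha_f(\Delta_Q)+C\ell^{-1-d/p}\|\psi\|_{L^p(\Delta_Q)}.
\end{equation}
The normalized $L^p$ and $L^2$ norms of an affine function on $\Delta_Q$ are comparable. We apply this to the affine function which realizes $\alpha_\psi(\Delta_Q)$ and obtain, since $p\geq2$,
\begin{equation}
    \ell^{-1-d/p}\|\psi\|_{L^p(\Delta_Q)}\leq C\alpha_\psi(\Delta_Q)+C\ell^{-1-d/2}\|\psi\|_{L^2(\Delta_Q)}.
\end{equation}
This is the required bound.

\emph{Step 3. We estimate $\beta_\nu(x,t)$.}
We have $\dist(y,V)\leq\zeta(y)+G(\pi(y))$. With $U=\{y\in B_Q\mid\zeta(y)<G(\pi(y))\}$, it follows that
\begin{equation}\label{beta_split}
    \beta_\nu(x,t)^2\ell^d\leq C\int_{B_Q}\frac{\zeta^2}{\ell^2}\,d\nu+\frac{C}{\ell^2}\int_U(G\circ\pi)^2\,d\nu.
\end{equation}
For $s>0$, let $U_s=\{y\in U\mid s<G(\pi(y))\leq2s\}$. This set is empty unless $s\leq C\ell$. Let $(z_j)$ be a maximal $cs$-separated subset of $\pi(U_s)$. If $c$ is small enough, the disks $P\cap B(z_j,cs/2)$ lie in $\Delta_Q\cap\{G>s/2\}$, and they are disjoint. Since $\zeta\leq2s$ on $U_s$, the balls $B(F(z_j),Cs)$ cover $U_s$, and each of them has $\nu$-measure at most $Cs^d$. Therefore
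\begin{equation}
    \nu(U_s)\leq C\HH^d(\Delta_Q\cap\{G>s/2\}).
\end{equation}
We multiply by $4s^2$ and sum over the powers $s$ of $2$:
\begin{equation}
    \int_U(G\circ\pi)^2\,d\nu\leq C\int_{\Delta_Q}G^2\,d\HH^d\leq C\alpha_f(\Delta_Q)^2\ell^{d+2}.
\end{equation}
Together with \eqref{beta_split}, this finishes the proof.
\end{proof}

\section{Sets of Large Width}
\subsection{Weighted Covers}
All the constants of this subsection depend only on $n$.

\begin{thm}[Weighted covers]\label{thm_cover}
There exist $\kappa_0,c_0\in(0,1)$ and $w_0\geq1$ with the following property. Let $E\subset\R^n$ be a compact set with $\UW_{d-1}(E)>w_0$, and let $a$ be a Carleson family. Then there exists a unit cube $R$ such that
\begin{equation}
    \sum_i\ell(Q_i)^de^{-\kappa_0J_a(Q_i)}\geq c_0
\end{equation}
for every finite cover $(Q_i)$ of $E\cap R$ by dyadic subcubes of $R$.
\end{thm}

Starting from cheap covers, we will move $E$ by a bounded distance onto a set of locally small area, and then apply Theorem \ref{thm_LLNR}. There are two intermediate results.
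\begin{enumerate}
    \item \emph{The set can be moved onto a set of finite area which stays near the cubes $Q_i$.} We need no bound on this area.
    \item \emph{The area can be divided by a fixed factor each time we pass from a level set of $u$ to the next larger one.} The cubes $Q_i$ contribute an error term at each passage.
\end{enumerate}

\subsubsection{Reduction to a Set of Finite Area}
\begin{lem}\label{lem_finite}
There exists $\Lambda\geq2\sqrt n$ with the following property. Let $E$ be a nonempty compact set, covered by finitely many cubes $Q_i\in\DD$ of centers $x_i$ and sidelengths $\ell_i\leq\Lambda^{-1}$. Assume that
\begin{equation}\label{packing}
    \sum_{Q_i\subset P}\ell_i^{d+1/2}\leq\ell(P)^{d+1/2}\quad\text{for all }P\in\DD.
\end{equation}
Then there is a continuous map $g\colon E\to\R^n$ such that $|g-\id|\leq1$, $\HH^d(g(E))<\infty$ and $g(E)\subset\bigcup_iB(x_i,2\Lambda\ell_i)$.
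\end{lem}

\begin{proof}
The constants $C$ below do not depend on $\Lambda$. Define on $\R^n$
\begin{equation}
    \rho(x)=\max\left\{\Lambda\min_i\ell_i,\ \max_i\left(\Lambda\ell_i-\dist(x,Q_i)\right)\right\}.
\end{equation}
This function is $1$-Lipschitz, bounded away from $0$, and at most $1$. Let $d_\rho(x,y)$ be the infimum of $\int\rho^{-1}\,ds$ over the rectifiable paths from $x$ to $y$ in $\R^n$. This metric induces the usual topology. At arclength $s$ from $x$ we have $\rho\leq\rho(x)+s$, so
\begin{equation}\label{qh}
    d_\rho(x,y)\geq\log\left(1+\frac{|x-y|}{\rho(x)}\right).
\end{equation}

Fix $x\in E$ and write $\rho=\rho(x)$. By \eqref{qh}, the closed $d_\rho$-ball of center $x$ and radius $\log(3/2)$ lies in $\overline B(x,\rho/2)$. On this Euclidean ball, $d_\rho(y,z)\leq2|y-z|/\rho$. If $Q_i$ meets $\overline B(x,\rho/2)$, then $\Lambda\ell_i-\rho/2\leq\rho$, so $\ell_i\leq2\rho/\Lambda\leq\rho$. These cubes $Q_i$ are contained in at most $2^n$ cubes of $\DD$ with sidelength in $[\rho,2\rho)$. By \eqref{packing}, the content $\HH^{d+1}_\infty$ of $E\cap\overline B(x,\rho/2)$ for the metric $d_\rho$ is at most
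\begin{equation}
    C\sum_i(\ell_i/\rho)^{d+1}\leq C\Lambda^{-1/2}\sum_i(\ell_i/\rho)^{d+1/2}\leq C\Lambda^{-1/2},
\end{equation}
where we sum over the cubes which meet the ball. We fix $\Lambda$ so large that Theorem \ref{thm_LLNR} applies to $(E,d_\rho)$ with $m=d+1$ and $r=\log(3/2)$.

We obtain a finite cover of $E$ by nonempty relatively open sets $U_j$, of multiplicity at most $d+1$ and of $d_\rho$-diameter at most $\log2$. By \eqref{qh}, $|x-y|\leq\rho(x)$ for all $x,y\in U_j$. Choose points $y_j\in U_j$ and a partition of unity $(\chi_j)$ subordinate to the cover, and set $g=\sum_j\chi_jy_j$. The set $g(E)$ lies in finitely many simplices of dimension at most $d$, and $|g(x)-x|\leq\rho(x)\leq1$.

Finally, let $x\in E$. Since $x$ belongs to one of the cubes, there is an index $i$ such that $\rho(x)=\Lambda\ell_i-\dist(x,Q_i)$. Then $\dist(g(x),Q_i)\leq\Lambda\ell_i$, so $g(x)\in B(x_i,2\Lambda\ell_i)$.
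\end{proof}

\subsubsection{Reduction of the Area}\label{sub_levels}
We fix a Carleson family, an integer $N$ and the function $u$ of \eqref{def_u}. We also fix finitely many balls $B_i=B(x_i,r_i)$ with $r_i\leq1/2$. Let $M\geq4$ be larger than the constant of Lemma \ref{lem_u}(iii). Its value will be chosen in Lemma \ref{lem_cell}. We set $\Omega_0=\R^n$ and
\begin{equation}
    \Omega_k=\{u>kM\}\quad\text{for }k\geq1.
\end{equation}
By Lemma \ref{lem_u}(iii),
\begin{equation}\label{porous}
    \dist(x,\R^n\setminus\Omega_k)\leq2^{-k}\quad\text{for all }x\in\R^n,\ k\geq1.
\end{equation}
The \emph{level} of $B_i$ is the largest integer $k_i\geq0$ such that $2B_i\subset\Omega_{k_i}$. It exists because $u$ is bounded. By \eqref{porous} and $r_i\leq1/2$, we have $2r_i\leq2^{-k_i}$. For $k\geq1$, we define an open set and a measure by
\begin{equation}
    X_k=\Omega_k\cup\bigcup_{k_i\leq k}(1+2^{k_i-k})B_i,\qquad\sigma_k=\sum_{k_i\leq k}2^{n(k-k_i)}r_i^{d-n}\,\LL^n\mres2B_i.
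\end{equation}
Each $X_k$ contains all the balls $B_i$. Since $2B_i\subset\Omega_{k+1}$ when $k_i=k+1$, we have
\begin{equation}\label{X_next}
    X_{k+1}=\Omega_{k+1}\cup\bigcup_{k_i\leq k}(1+2^{k_i-k-1})B_i,
\end{equation}
and in particular $\overline{X_{k+1}}\subset X_k$.

We first work in a single bounded open set $Y$. Recall that $\varepsilon$ is defined in \eqref{def_eps}.

\begin{lem}\label{lem_cell}
If $M$ is large enough (depending only on $n$), the following holds. Let $k\geq1$ and let $T\subset X_{k+1}$ be a compact set with $\HH^d(T)<\infty$. Let $Y$ be a bounded open set, and put
\begin{equation}
    X=X_k\cap Y,\qquad Y'=\{x\mid\dist(x,\R^n\setminus Y)>M2^{-k}\}.
\end{equation}
Then there is a Lipschitz map $g\colon\R^n\to\R^n$, equal to the identity outside $X$, such that $g(X)\subset X$ and
\begin{equation}\label{cell}
    \HH^d(g(T\cap Y))\leq3\varepsilon\HH^d(T\cap Y)+3\HH^d(T\cap Y\setminus Y')+C\sigma_k(Y).
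\end{equation}
\end{lem}

\begin{proof}
No constant in this proof depends on $M$. We may assume $\HH^d(T\cap Y)>0$, as otherwise the identity is a solution.

\emph{Step 1. We construct a quasiminimizing sequence.}
Let $D=X_{k+1}\cap Y'$. Its closure is a compact subset of $X$. For a Borel set $F$, let
\begin{equation}
    \EE(F)=\varepsilon\HH^d(F\cap D)+\HH^d(F\setminus D).
\end{equation}
Let $\mathcal{G}$ be the set of finite compositions of deformations in balls contained in $X$. A map $g\in\mathcal{G}$ is Lipschitz, is the identity outside $X$ and sends $X$ into $X$. Since $T\cap Y=T\cap X$, the set $g(T\cap Y)=g(T)\cap X$ is relatively closed in $X$, and it has finite measure. Let $m$ be the infimum of $\EE(g(T\cap Y))$ over $g\in\mathcal{G}$. As $T\cap Y'\subset D$, the identity map gives
\begin{equation}\label{m0}
    m\leq m_0:=\varepsilon\HH^d(T\cap Y)+\HH^d(T\cap Y\setminus Y').
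\end{equation}

Choose $g_j\in\mathcal{G}$ such that the sets $T_j=g_j(T\cap Y)$ satisfy $\EE(T_j)\to m$. If $f$ is a deformation in a ball contained in $X$, then $f\circ g_j\in\mathcal{G}$, so
\begin{equation}
    m\leq\EE(T_j\setminus W_f)+\EE(f(T_j\cap W_f)).
\end{equation}
Since $\varepsilon\HH^d\leq\EE\leq\HH^d$, this implies
\begin{equation}
    \varepsilon\HH^d(T_j\cap W_f)\leq\HH^d(f(T_j\cap W_f))+\EE(T_j)-m.
\end{equation}
This is \eqref{quasi} with $K=\varepsilon^{-1}$. After extraction, $\HH^d\mres T_j$ converges weakly in $X$ to a measure $\nu$ to which Proposition \ref{prop_limit} applies. We have
\begin{equation}\label{nu_mass}
    \nu(X)\leq\liminf_j\HH^d(T_j)\leq\varepsilon^{-1}m.
\end{equation}
Moreover, $\HH^d(T_j)\leq\EE(T_j)+\HH^d(T_j\cap\overline D)$ and $\overline D$ is compact in $X$, so
\begin{equation}\label{limsup}
    \limsup_j\HH^d(T_j)\leq m+\nu(\overline D).
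\end{equation}

To estimate $\nu(\overline D)$, we introduce the continuous function
\begin{equation}
    v(x)=\min\left\{u(x)-kM,\ 2^k\dist(x,\R^n\setminus Y)\right\}
\end{equation}
and, for $k_i\leq k$,
\begin{equation}
    s_i=2^{k_i-k-1}r_i,\qquad D_i=\overline{Y'}\cap\overline B(x_i,r_i+s_i).
\end{equation}
By \eqref{X_next},
\begin{equation}\label{D_split}
    \overline D\subset\{v\geq M\}\cup\bigcup_{k_i\leq k}D_i.
\end{equation}

\emph{Step 2. We prove that $\nu(\{v\geq M\})\leq m$ if $M$ is large enough.}
The argument is of John--Nirenberg type. For $t\geq0$, the open set $O_t=\{v>t\}$ lies in $\Omega_k\cap Y\subset X$. Let $x\in O_t\cap\spt(\nu)$, let $x'$ be a nearest point of $\R^n\setminus O_t$, and let $s=|x-x'|/15$. Then $B(x,15s)\subset O_t$, and $15s\leq2^{-k}$ by \eqref{porous}. Proposition \ref{prop_limit} gives $\nu(B(x,5s))\leq Cs^d$, as well as a graph $\Gamma$ such that $\nu(\Gamma\cap B(x,s))\geq C_0^{-1}s^d$. Since $\nu\leq\varepsilon^{-1}\HH^d$, Lemma \ref{lem_u}(ii) gives
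\begin{equation}
    \int_{\Gamma\cap B(x,s)}u_s\,d\nu\leq Cs^d.
\end{equation}
By Markov's inequality, $u_s\leq C$ on a set $G\subset B(x,s)$ with $\nu(G)\geq(2C_0)^{-1}s^d$.

Let $y\in G$, so that $|y-x'|\leq16s$. As $v(x')\leq t$, there are two cases. If $u(x')\leq kM+t$, then Lemma \ref{lem_u}(i) gives
\begin{equation}
    u(y)=u^s(y)+u_s(y)\leq u^s(x')+C\leq kM+t+C.
\end{equation}
If $2^k\dist(x',\R^n\setminus Y)\leq t$, then $2^k\dist(y,\R^n\setminus Y)\leq t+2$. In both cases $v(y)\leq t+\tau$, where $\tau\geq2$ depends only on $n$. We have shown that
\begin{equation}
    \nu(B(x,5s))\leq C\nu(B(x,s)\setminus O_{t+\tau}).
\end{equation}
By the Vitali covering lemma, we can select disjoint balls $B(x,s)$ of this kind such that the balls $B(x,5s)$ cover $O_t\cap\spt(\nu)$. Hence $\nu(O_t)\leq C\nu(O_t\setminus O_{t+\tau})$. As $\nu$ is finite, this reads
\begin{equation}
    \nu(O_{t+\tau})\leq(1-C^{-1})\nu(O_t).
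\end{equation}
Choose an integer $q$ with $(1-C^{-1})^q\leq\varepsilon$, and require $M>q\tau$. By \eqref{nu_mass},
\begin{equation}
    \nu(\{v\geq M\})\leq\nu(O_{q\tau})\leq\varepsilon\nu(X)\leq m.
\end{equation}

\emph{Step 3. We prove that $\sum_{k_i\leq k}\nu(D_i)\leq C\sigma_k(Y)$, and we conclude.}
We have $s_i\leq2^{-k}$ and $r_i+2s_i=(1+2^{k_i-k})r_i$. Thus $B(x,s_i)\subset X\cap2B_i$ for all $x\in D_i$. Take a maximal $s_i/3$-separated subset of $D_i\cap\spt(\nu)$. The balls of radius $s_i/3$ around its points cover $D_i\cap\spt(\nu)$, and each has $\nu$-measure at most $Cs_i^d$ by Proposition \ref{prop_limit}(i). The concentric balls of radius $s_i/6$ are disjoint and lie in $Y\cap2B_i$. Therefore
\begin{equation}
    \nu(D_i)\leq Cs_i^{d-n}\LL^n(Y\cap2B_i)\leq C2^{n(k-k_i)}r_i^{d-n}\LL^n(Y\cap2B_i),
\end{equation}
and the claim follows by summation.

Now \eqref{limsup} and \eqref{D_split} give $\limsup_j\HH^d(T_j)\leq2m+C\sigma_k(Y)$. Since $m\leq m_0$ and $m_0>0$, the map $g_j$ satisfies \eqref{cell} for $j$ large.
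\end{proof}

The constant $M$ is now fixed. The map of Lemma \ref{lem_cell} can move a point anywhere in $Y$. To control the displacement, we apply the lemma in small cells whose walls are chosen where $T$ has little area.

\begin{lem}\label{lem_level}
There exists $C_2\geq1$ with the following property. Let $k\geq1$ and let $T\subset X_{k+1}$ be a compact set with $\HH^d(T)<\infty$. Then there is a Lipschitz map $g\colon\R^n\to\R^n$ such that $|g-\id|\leq C_22^{-k}$, $g(T)\subset X_k$ and, for every ball $B(x,r)$,
\begin{equation}\label{level}
    \HH^d(g(T)\cap B(x,r))\leq2^{-n-1}\HH^d(T\cap B(x,r'))+C\sigma_k(B(x,r')),
\end{equation}
where $r'=r+C_22^{-k}$.
\end{lem}

\begin{proof}
Set $H=2\cdot7^n\varepsilon^{-1}M2^{-k}$ and define $C_2$ by $C_22^{-k}=10H$. Let $(y_j)$ be a maximal subset of $T$ with mutual distances $\geq H$. It is finite, the balls $B(y_j,H)$ cover $T$, and no point belongs to more than $7^n$ balls $B(y_j,3H)$. By Fubini's theorem, we can choose $t_j\in[H,2H]$ such that the shell
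\begin{equation}
    A_j=\left\{y\ \middle|\ \big||y-y_j|-t_j\big|\leq M2^{-k}\right\}\subset B(y_j,3H)
\end{equation}
satisfies
\begin{equation}\label{shell}
    \HH^d(T\cap A_j)\leq7^{-n}\varepsilon\,\HH^d(T\cap B(y_j,3H)).
\end{equation}
Let $A=\bigcup_jA_j$, and consider the disjoint open sets
\begin{equation}
    Y_j=B(y_j,t_j)\setminus\bigcup_{i<j}\overline B(y_i,t_i).
\end{equation}
Their boundaries lie in the union of the spheres $\partial B(y_i,t_i)$, and so does $T\setminus\bigcup_jY_j$. In the notation of Lemma \ref{lem_cell}, it follows that $Y_j\setminus Y_j'\subset A$ and $T\setminus\bigcup_jY_j\subset A$.

We apply Lemma \ref{lem_cell} to $T$ in each $Y_j$, and we let $g$ be the composition of the resulting maps. Each of them preserves its cell and is the identity elsewhere. Thus $|g-\id|\leq4H$ and $g(T)\subset X_k$. The cells which meet $B(x,r)$ lie in $B'=B(x,r+4H)$. We sum \eqref{cell} over these cells and add the part of $T\cap B(x,r)$ which is in no cell:
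\begin{equation}
    \HH^d(g(T)\cap B(x,r))\leq3\varepsilon\HH^d(T\cap B')+3\HH^d(T\cap A\cap B')+C\sigma_k(B').
\end{equation}
If $A_j$ meets $B'$, then $B(y_j,3H)\subset B(x,r')$. By \eqref{shell} and the bound on the overlap, $\HH^d(T\cap A\cap B')\leq\varepsilon\HH^d(T\cap B(x,r'))$. This proves \eqref{level}, because $6\varepsilon=2^{-n-1}$.
\end{proof}

\subsubsection{Proof of the Theorem on Weighted Covers}
\begin{proof}[Proof of Theorem \ref{thm_cover}]
We take $\kappa_0=1/M\leq1/4$ and $w_0=3+2C_2$. The constant $c_0$ is chosen below. We write $h(Q)=\ell(Q)^de^{-\kappa_0J_a(Q)}$. Assume that $E$ is nonempty and that, for every unit cube $R$, the set $E\cap R$ has a finite cover by dyadic subcubes of $R$ with $\sum h(Q)<c_0$. We are going to prove that $\UW_{d-1}(E)\leq w_0$.

\emph{Step 1. We move $E$ onto a set $S$ of finite area.}
Finitely many unit cubes meet $E$. Let $2^{-N}$ be the smallest sidelength in the corresponding covers. In each of these unit cubes $R$, we choose a cover of $E\cap R$ which minimizes $\sum h(Q)$ among the covers by subcubes of sidelength $\geq2^{-N}$. Let $(Q_i)$ be the family of all the chosen cubes, with centers $x_i$ and sidelengths $\ell_i$. Then
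\begin{equation}\label{cheap}
    \sum_{Q_i\subset R}h(Q_i)<c_0\quad\text{for every unit cube }R.
\end{equation}
By minimality, $\sum_{Q_i\subset P}h(Q_i)\leq h(P)$ for all $P\in\DD$. Since $a\leq1$, we have $J_a(Q_i)\leq J_a(P)+\log_2(\ell(P)/\ell_i)$ when $Q_i\subset P$. As $\kappa_0\leq1/4$, this gives
\begin{equation}
    \frac{h(Q_i)}{h(P)}\geq\left(\frac{\ell_i}{\ell(P)}\right)^{d+1/2},
\end{equation}
and \eqref{packing} follows. Taking for $P$ a unit cube, for which $h(P)\geq1/2$, we also get $\ell_i^{d+1/2}\leq2c_0$. We assume $c_0$ so small that
\begin{equation}
    r_i:=2\Lambda\ell_i\leq\tfrac12.
\end{equation}
Lemma \ref{lem_finite} gives a continuous map $g_0\colon E\to\R^n$ with $|g_0-\id|\leq1$, whose image $S$ has finite $\HH^d$ measure and lies in the union of the balls $B_i=B(x_i,r_i)$. We use these balls and this integer $N$ in the setting of Section \ref{sub_levels}.

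\emph{Step 2. We prove that}
\begin{equation}\label{level_weight}
    r_i^de^{-k_i}\leq Ch(Q_i).
\end{equation}
By definition of $k_i$, there is a point $y\in2B_i$ with $u(y)\leq(k_i+1)M$. Let $s=\ell_i/2$. Every cube $P\supset Q_i$ has $\ell(P)>s$ and $\varphi_P(x_i)=1$. By Lemma \ref{lem_u}(i),
\begin{equation}
    J_a(Q_i)\leq u^s(x_i)\leq u^s(y)+C\leq(k_i+1)M+C.
\end{equation}
Hence $\kappa_0J_a(Q_i)\leq k_i+C$, which gives \eqref{level_weight}.

\emph{Step 3. We iterate Lemma \ref{lem_level}.}
Let $q$ be an integer so large that $2^{-(n+1)q}\HH^d(S)\leq c_0$. The set $S_{q+1}=S$ lies in $X_{q+1}$. For $k=q,q-1,\dots,1$, we apply Lemma \ref{lem_level} to $S_{k+1}$ and we obtain a compact set $S_k=g_k(S_{k+1})\subset X_k$ of finite measure. Fix $x\in\R^n$ and let $B=B(x,2+C_2)$. Chaining the inequalities \eqref{level}, we get
\begin{equation}
    \HH^d(S_1\cap B(x,2))\leq c_0+C\sum_{k\geq1}2^{-(n+1)k}\sigma_k(B).
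\end{equation}
Let $I$ be the set of indices $i$ such that $2B_i$ meets $B$. The cubes $Q_i$, $i\in I$, lie in at most $C$ unit cubes. By the definition of $\sigma_k$, \eqref{level_weight} and \eqref{cheap},
\begin{align}
    \sum_{k\geq1}2^{-(n+1)k}\sigma_k(B)&\leq C\sum_{i\in I}r_i^d\sum_{k\geq k_i}2^{-(n+1)k}2^{n(k-k_i)}\\
    &\leq C\sum_{i\in I}r_i^d\,2^{-(n+1)k_i}\leq C\sum_{i\in I}h(Q_i)\leq Cc_0.
\end{align}
Thus $\HH^d_\infty(S_1\cap\overline B(x,1))\leq Cc_0$ for every $x$. If $c_0$ is small enough, Theorem \ref{thm_LLNR} gives $\UW_{d-1}(S_1)\leq1$. The map $g_1\circ\dots\circ g_q\circ g_0$ sends $E$ onto $S_1$ and moves points by at most $1+C_2$. By \eqref{width_move}, $\UW_{d-1}(E)\leq3+2C_2=w_0$.
\end{proof}

\subsection{The Frostman Measure}
\begin{thm}[Frostman measure]\label{thm_frostman}
There exist $c,\kappa\in(0,1)$ (depending on $n$, $p$) with the following property. Let $E\subset\R^n$ be compact and let $0<w\leq\UW_{d-1}(E)$. Then there exist a closed ball $B$ of radius $w$ and a measure $\mu\in\mathcal{M}(E)$, supported in $B$ and of mass $cw^d$, such that for all $x\in E$ and $0<r\leq w$,
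\begin{equation}\label{frostman}
    \theta_\mu(x,r)\leq\exp\left(-\kappa\int_r^w\left[\beta_\mu(x,t)^2+\eta_E(x,t)^2\right]\frac{dt}{t}\right).
\end{equation}
\end{thm}

\begin{proof}
The statement is invariant under dilations, so we assume $w=w_0+\sqrt n$.

\emph{Step 1. We find a unit cube $R$ such that, for every Carleson family $a$ and every finite cover $(Q_i)$ of $E\cap R$ by dyadic subcubes of $R$,}
\begin{equation}\label{good_cube}
    \sum_i\ell(Q_i)^d\exp\left(-5^{-n}\kappa_0J_a(Q_i)\right)\geq c_0.
\end{equation}
If there is no such cube, each unit cube $R$ comes with a Carleson family $a_R$ and a cover for which \eqref{good_cube} fails. Set $a(Q)=5^{-n}a_R(Q)$ for $Q\subset R$. The cubes of a sum \eqref{carleson} lie in at most $5^n$ unit cubes, so $a$ is a Carleson family. It contradicts Theorem \ref{thm_cover}.

\emph{Step 2. We find $c_1,\kappa\in(0,1)$ such that, for every $\nu\in\mathcal{M}(E)$, there is a measure $\mu$ on $E\cap\overline R$ of mass $c_1$ satisfying}
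\begin{equation}\label{mu_nu}
    \theta_\mu(x,r)\exp\left(\kappa\int_r^1\omega_\nu(x,t)\,\frac{dt}{t}\right)\leq1\quad\text{for }x\in E,\ 0<r\leq1.
\end{equation}
Let $a=C_1^{-1}b$ be the Carleson family of Lemma \ref{lem_carleson}, where we may assume $C_1\geq1$. We set $\kappa=5^{-n}\kappa_0/C_1$ and
\begin{equation}
    h(Q)=\ell(Q)^d\exp\Big(-\kappa\sum_{P\supset Q}b(P)\Big).
\end{equation}
By \eqref{good_cube} and Lemma \ref{lem_dyadic}, for each $N$ there is a measure $\mu_N$ on $E\cap R$, of mass $c_0$, such that $\mu_N(Q)\leq h(Q)$ for all $Q\in\DD$ with $\ell(Q)\geq2^{-N}$.

Fix $x\in E$ and $0<r\leq1$, and let $\ell$ be the power of $2$ in $[r,2r)$. The ball $B(x,r)$ meets at most $3^n$ cubes $Q\in\DD$ of sidelength $\ell$. For such a cube and for $P\supset Q$, we have $x\in3P$. The intervals of scales attached to these cubes $P$ in \eqref{def_b} cover $[8\sqrt n\,\ell,16\sqrt n]$. As $\omega_\nu\leq C$ on the remaining scales,
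\begin{equation}
    \int_r^1\omega_\nu(x,t)\,\frac{dt}{t}\leq C+\sum_{P\supset Q}b(P).
\end{equation}
Consequently, for $N$ large,
\begin{equation}
    \mu_N(B(x,r))\leq Cr^d\exp\left(-\kappa\int_r^1\omega_\nu(x,t)\,\frac{dt}{t}\right).
\end{equation}
The ball is open, so this inequality passes to a subsequential weak limit of $(\mu_N)$. We obtain $\mu$ by dividing this limit by $C$.

\emph{Step 3. We solve \eqref{mu_nu} with $\nu=\mu$.}
Let $\mathcal{K}$ be the set of measures in $\mathcal{M}(E)$ which are supported in $\overline R$ and have mass $c_1$. It is convex, and it is compact and metrizable for the weak topology. The measures of Step 2 belong to $\mathcal{K}$, by \eqref{mu_nu} and because $c_1\leq1$. Applying Step 2 to $\nu=0$ shows that $\mathcal{K}\neq\emptyset$. For $\nu\in\mathcal{K}$, let $\Phi(\nu)$ be the set of $\mu\in\mathcal{K}$ which satisfy \eqref{mu_nu}. It is nonempty and convex.

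We check that $\Phi$ has a closed graph. The map $\mu\mapsto\theta_\mu(x,r)$ is lower semicontinuous, and so is $\nu\mapsto\beta_\nu(x,t)$. Indeed, let $\nu_j\to\nu$, and pass to a subsequence along which $\beta_{\nu_j}(x,t)$ tends to its lower limit. We can choose planes $V_j$ which realize $\beta_{\nu_j}(x,t)$ and meet $\overline B(x,t)$. After a further extraction, $\dist(\cdot,V_j)$ converges uniformly on the ball to $\dist(\cdot,V)$ for some plane $V$. Then
\begin{equation}
    \int_{B(x,t)}\dist(y,V)^2\,d\nu\leq\liminf_j\int_{B(x,t)}\dist(y,V_j)^2\,d\nu_j,
\end{equation}
as required. By Fatou's lemma, the left-hand side of \eqref{mu_nu} is lower semicontinuous in $(\mu,\nu)$, so the graph is closed.

The Kakutani--Fan--Glicksberg theorem \cite{Glicksberg} states that a correspondence with closed graph and nonempty convex values, from a nonempty compact convex subset of a Hausdorff locally convex space to itself, has a fixed point. We obtain a measure $\mu\in\Phi(\mu)$.

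Finally, $\int_1^w\omega_\mu(x,t)\,dt/t\leq C$, so $\mu$ satisfies \eqref{frostman} up to a factor $C\geq1$. Dividing $\mu$ by this factor only decreases $\beta_\mu$, and gives \eqref{frostman}. The cube $\overline R$ lies in a closed ball of radius $w$.
\end{proof}

\section{Applications}
\subsection{Singular Integrals and Capacity}
We call \emph{odd kernel} an odd function $k\in C^2(\R^n\setminus\{0\})$ such that $|x|^{d+j}|\nabla^jk(x)|$ is bounded for $j=0,1,2$. It is \emph{bounded on $L^2(\mu)$} if the operators
\begin{equation}
    f\mapsto\int_{|\cdot-y|>\delta}k(\cdot-y)f(y)\,d\mu(y)
\end{equation}
are bounded on $L^2(\mu)$ uniformly in $\delta>0$. We use the following criterion. The first conclusion is \cite[Theorem 1]{Girela}. The second follows from the results of \cite{Girela} and \cite{Prat}, and is used in this way in \cite{DV}.

\begin{thm}[Girela-Sarri\'on, Prat]\label{thm_criterion}
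Let $F\subset\R^n$ be compact. Let $\mu$ be a finite measure on $F$ such that $\theta_\mu(x,r)\leq1$ for all $x\in\R^n$ and $r>0$, and
\begin{equation}
    \int_0^\infty\beta_\mu(x,r)^2\theta_\mu(x,r)\,\frac{dr}{r}\leq1\quad\text{for all }x\in F.
\end{equation}
Then every odd kernel is bounded on $L^2(\mu)$, and $\gamma_d(F)\geq c(n)\mu(F)$.
\end{thm}

\begin{cor}[Capacity]\label{cor_capacity}
Let $E\subset\R^n$ be compact and let $0<w\leq\UW_{d-1}(E)$. There exists a closed ball $B$ of radius $w$ such that
\begin{equation}
    \gamma_d(E\cap B)\geq c(n)\,w^d.
\end{equation}
Moreover, $E\cap B$ carries a measure $\mu\in\mathcal{M}(E)$, of mass at least $c(n)w^d$, such that every odd kernel is bounded on $L^2(\mu)$.
\end{cor}

\begin{proof}
Let $B$ and $\mu$ be given by Theorem \ref{thm_frostman} with $p=2$. Fix $x\in E$ and set $J(r)=\int_r^w\beta_\mu(x,t)^2\,dt/t$. By \eqref{frostman},
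\begin{equation}
    \int_0^w\beta_\mu(x,r)^2\theta_\mu(x,r)\,\frac{dr}{r}\leq\int_0^w-J'(r)e^{-\kappa J(r)}\,dr\leq\frac1\kappa.
\end{equation}
For $r\geq w$, we have $\beta_\mu(x,r)^2\leq\theta_\mu(x,r)\leq(w/r)^d$, so the integral over $[w,\infty)$ is at most $1$. Both $\beta_\mu^2$ and $\theta_\mu$ are homogeneous of degree $1$ in $\mu$. Theorem \ref{thm_criterion} therefore applies to $C^{-1}\mu$ on $F=E\cap B$.
\end{proof}

\begin{exa}
Let $f\colon[0,1]^d\to\R^n$ be any continuous map such that the images of opposite faces are at distance at least $w$. By Lebesgue's covering theorem, every open cover of the cube of multiplicity at most $d$ has an element which meets two opposite faces. Hence the image of $f$ has $(d-1)$-width at least $w$, and capacity at least $c(n)w^d$. Flat cubes show that the power $w^d$ is the correct one.
\end{exa}

\subsection{Hausdorff Dimension}
For $0<\alpha<1$, we say that $E$ is \emph{$\alpha$-porous along $d$-planes} if there is $r_0>0$ such that every flat $d$-disk of radius $r\leq r_0$ contains a point at distance at least $\alpha r$ from $E$.

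\begin{cor}[Dimension]\label{cor_dimension}
Let $E\subset\R^n$ be a compact set of topological dimension at least $d$.
\begin{enumerate}[label=(\roman*)]
    \item Let $\delta\geq0$. If for $\HH^d$-a.e. $x\in E$,
    \begin{equation}\label{mean}
        \liminf_{r\to0}\frac{1}{\log(1/r)}\int_r^1\eta_E(x,t)^2\,\frac{dt}{t}\geq\delta,
    \end{equation}
    then $\dim_HE\geq d+\kappa\delta$.
    \item Let $q=2$ if $d=1$, and let $q>d$ if $d\geq2$. If $E$ is $\alpha$-porous along $d$-planes, then $\dim_HE\geq d+c(n,q)\alpha^q$.
\end{enumerate}
\end{cor}

\begin{proof}
The width $\UW_{d-1}(E)$ is positive. Let $\mu$ be given by Theorem \ref{thm_frostman}. As $\mu\in\mathcal{M}(E)$, it vanishes on the $\HH^d$-negligible sets. By \eqref{frostman} and \eqref{mean},
\begin{equation}
    \liminf_{r\to0}\frac{\log\mu(B(x,r))}{\log r}\geq d+\kappa\delta\quad\text{for }\mu\text{-a.e. }x.
\end{equation}
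The mass distribution principle gives (i).

For (ii), let $x\in E$, $r\leq r_0$, and let $V$ be a $d$-plane containing a point $y\in B(x,r/2)$. There is $z\in V\cap B(y,r/4)$ with $\dist(z,E)\geq\alpha r/4$. Then $\dist(\cdot,E)\geq\alpha r/8$ on the ball $B(z,\alpha r/8)\subset B(x,r)$. It follows that $\eta_E(x,r)\geq c\alpha^{1+d/p}$, and (i) gives $\dim_HE\geq d+c\alpha^{2+2d/p}$. The range \eqref{range} allows us to choose $p$ with $2+2d/p\leq q$.
\end{proof}

\subsection{Fractal Percolation}
Fix an integer $b\geq2$ and a probability $\mathsf{p}<1$. For each $j\geq1$, every closed $b$-adic cube of $\R^n$ of generation $j$ (that is, of sidelength $b^{-j}$) is retained with probability $\mathsf{p}$ and discarded otherwise, independently of all the other cubes. Let $F$ be the set of points of $[0,1]^n$ which belong to a retained cube of each generation. It contains the usual limit set of Mandelbrot's fractal percolation.

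In the plane, the curves contained in the limit set have dimension larger than $1$ \cite{Chayes,BCJM}. In $\R^3$, the limit set contains separating sheets with positive probability when $\mathsf{p}$ is close to $1$ \cite{CCGS}. We obtain a dimension gap for the subsets of every topological dimension.

\begin{cor}\label{cor_percolation}
There exists $\tau>0$ (depending on $n$, $b$, $\mathsf{p}$) such that, almost surely, every compact set $E\subset F$ of topological dimension at least $d$ satisfies $\dim_HE\geq d+\tau$.
\end{cor}

\begin{proof}
We take $p=2$, and the constants may depend on $n$, $b$, $\mathsf{p}$. Let $m\geq1$ be an integer. We say that a cube $Q$ of generation $j$ is \emph{pierced} if every segment of length $b^{-j}$ in $13Q$ contains a point $z$ such that all the cubes of generation $j+m$ meeting $\overline B(z,b^{-j-m})$ are discarded. Such a point satisfies $\dist(z,F)\geq b^{-j-m}$.

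\emph{Step 1. We prove that a cube fails to be pierced with probability at most $\delta_m$, where $\delta_m\to0$.}
A similar count of holes along lines appears in \cite{BJJKP}. We rescale so that the cubes of generation $j+m$ have sidelength $1$. Each segment of length $b^m$ in $13Q$ is within Hausdorff distance $\sqrt n$ of a segment of length at least $b^m-2\sqrt n$ with endpoints in $\Z^n\cap13Q$. There are at most $(14b^m)^{2n}$ such lattice segments. For $m$ large, each of them contains $cb^m$ points $z'$ at mutual distances at least $7\sqrt n$.

For each $z'$, consider the event that all the cubes of generation $j+m$ meeting $\overline B(z',2\sqrt n)$ are discarded. Along a given lattice segment, these events are independent and have probability at least $c$. If one of them occurs on each lattice segment, then $Q$ is pierced. We can therefore take $\delta_m=(14b^m)^{2n}(1-c)^{cb^m}$.

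\emph{Step 2. We verify \eqref{mean}.}
Fix $m$ such that $4b^n\delta_m^{1/2}\leq1$. Whether a cube of generation $j$ is pierced depends only on generation $j+m$. Consider the event that some cube of generation $k$ in $[0,1]^n$ has at least $k/2$ unpierced cubes among its ancestors of generations $1,\dots,k$ (itself included). By independence, its probability is at most $b^{nk}2^k\delta_m^{k/2}\leq2^{-k}$. By the Borel--Cantelli lemma, almost surely this happens for finitely many $k$ only. We fix such a realization.

Let $E\subset F$ be compact and let $x\in E$ belong to a pierced cube $Q$ of generation $j$. Let $4b^{-j}\leq t\leq8b^{-j}$. A $d$-plane which meets $B(x,t/2)$ contains a segment of length $b^{-j}$ in $B(x,3t/4)\subset13Q$. This segment has a point at distance at least $b^{-j-m}$ from $E$. As in the proof of Corollary \ref{cor_dimension}(ii), we deduce that $\eta_E(x,t)\geq c$. The intervals $[4b^{-j},8b^{-j}]$ have disjoint interiors, so for every $x\in E$ and all large $k$,
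\begin{equation}
    \int_{b^{-k}}^1\eta_E(x,t)^2\,\frac{dt}{t}\geq ck.
\end{equation}
Thus \eqref{mean} holds with a deterministic $\delta>0$, and Corollary \ref{cor_dimension}(i) applies.
\end{proof}

\begin{appendices}
\section{The Dyadic Frostman Lemma}
We include the classical argument because our gauge depends on the position of the cube.

\begin{lem}\label{lem_dyadic}
Let $E\subset\R^n$, let $R$ be a unit cube, let $h\colon\DD\to(0,\infty)$ and let $c_0>0$. Assume that $\sum_ih(Q_i)\geq c_0$ for every finite cover of $E\cap R$ by dyadic subcubes of $R$. Then for every $N\in\N$, there is a measure $\mu_N$ of mass $c_0$, carried by a finite subset of $E\cap R$, such that $\mu_N(Q)\leq h(Q)$ for all $Q\in\DD$ with $\ell(Q)\geq2^{-N}$.
\end{lem}

\begin{proof}
For $Q\subset R$ of sidelength $2^{-N}$, let $f(Q)=h(Q)$ if $Q$ meets $E$, and $f(Q)=0$ otherwise. For the larger cubes $Q\subset R$, define inductively
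\begin{equation}
    f(Q)=\min\Big\{h(Q),\ \sum_{Q'}f(Q')\Big\},
\end{equation}
where $Q'$ ranges over the children of $Q$. Then $f(Q)$ is the sum of $h$ over some cover of $E\cap Q$, so $f(R)\geq c_0$. We give the mass $c_0$ to $R$, and we share the mass of each cube among its children in proportion to $f$. By induction, each cube $Q$ receives at most $f(Q)\leq h(Q)$. We finally place the mass of each cube of sidelength $2^{-N}$ at a point of $E$ in this cube.
\end{proof}
\end{appendices}

\end{document}
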